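\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\LL{{\mathcal L}}
\DeclareMathOperator\QI{QI}
\DeclareMathOperator\Comm{Comm}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\pos{pos}
\newcommand\pair[1]{{\ll}#1{\gg}}

\begin{document}
\title[Quasi-isometries of self-similar groups]{On the quasi-isometries of the group of $z^2-1$ and of Grigorchuk's groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  We prove that the iterated monodromy group of $z^2-1$ and Grigorchuk's torsion group of intermediate growth are quasi-isometrically rigid: a finitely generated group quasi-isometric to one of them is the same group, up to finite index and finite kernel.

  More precisely, all their quasi-isometries are at bounded distance from isomorphisms between finite-index subgroups. The same holds for a continuum of Grigorchuk's groups $G_\omega$, which we classify up to quasi-isometry.

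  In particular, the quasi-isometry group of the first Grigorchuk group is finitely presented and simple.
\end{abstract}
\maketitle

\section{Introduction}
Bartholdi and Grigorchuk~\cite{BG} studied the iterated monodromy group of $z^2-1$, now called the \emph{Basilica group}, and derived its properties from its action on the binary tree. This paper goes in the opposite direction: we start from the large-scale shape of the Cayley graph, and recover the tree, the action, and finally the group. The method also applies to a continuum of Grigorchuk's groups $G_\omega$ of intermediate growth~\cite{Gr}, including the first Grigorchuk group.

Write $\QI(G)$ for the group of quasi-isometries of $G$ modulo bounded distance. A \emph{commensuration} is an isomorphism between finite-index subgroups. The commensurations of $G$, identified when they agree on a finite-index subgroup, form the group $\Comm(G)$. We prove:

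\begin{thm}\label{thm:main}
  Let $G$ be the Basilica group, or a group $G_\omega$ where no two consecutive terms of $\omega$ are equal (see \S\ref{ss:grig}).
  \begin{enumerate}
  \item Every quasi-isometry of $G$ is at bounded distance from a commensuration (Propositions~\ref{prop:basilica} and~\ref{prop:grig});
  \item $\QI(G)\cong\Comm(G)$; for the first Grigorchuk group, this is R\"over's finitely presented simple group (Proposition~\ref{prop:qi});
  \item every finitely generated group quasi-isometric to $G$ has a finite-index subgroup that maps, with finite kernel, onto a finite-index subgroup of $G$ (Proposition~\ref{prop:rigid});
  \item two such groups $G_\omega,G_{\omega^*}$ are quasi-isometric if and only if, after a permutation of the three symbols, $\omega_n=\omega^*_n$ for all large $n$ (Proposition~\ref{prop:class}).
  \end{enumerate}
\end{thm}
For instance, a finitely generated group quasi-isometric to the first Grigorchuk group is a torsion group.

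The statement has the same form as Schwartz's theorem on non-uniform lattices of rank one~\cite{Sch}. Among amenable groups, the quasi-isometries of solvable Baumslag--Solitar groups~\cite{FM} and of lamplighter groups~\cite{EFW} have been determined, and are far from being all algebraic. For the groups considered here, much is known about particular quasi-isometry invariants, such as growth~\cite{Gr,EZ} and amenability~\cite{BV}. It is also known that isomorphisms and commensurations come from homeomorphisms of the boundary of the tree~\cite{LN,Ro}. To our knowledge, quasi-isometric rigidity had not been established for any weakly branch group, or any group of intermediate growth.

The proof has three steps. First, the commuting relations of $G$ force a quasi-isometry $f$ to induce a homeomorphism of the boundary of the tree. Next, we attach to each boundary point a stretch factor of $f$, and show that it is the reciprocal of that of $f^{-1}$. This step needs separate arguments for the two kinds of groups. Finally, $f$ is then almost isometric on certain graphs with very long edges, so it preserves their branch points, and then their labels.

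\section{Groups and Graphs}
Let $T=\{0,1\}^*$, with layers $T_n$ and boundary $\partial T$. The prefix of length $n$ of $\xi\in\partial T$ is $\xi_n$, and $|\xi\wedge\xi'|$ is the length of the longest common prefix. A vertex also stands for the \emph{cylinder} of rays through it, and \emph{deep} means ``of sufficiently large length''. Groups act on the left, and the \emph{restriction} $g|_v$ is defined by $g(vw)=g(v)g|_v(w)$. If $g$ fixes $T_1$ we write $g=\pair{g|_0,g|_1}$. The pointwise stabilizers of $U\subset\partial T$ and of $T_m$ are $N_U$ and $S_m$.

In each of the two cases below we define groups $G_n=F/R_n$, with $G=G_0$, such that the restrictions of $G_n$ at $T_1$ lie in $G_{n+1}$. The same formulas define restrictions of words in $F$. We also define metric graphs $\Gamma_n$ with $\pi_1(\Gamma_n)=R_n$, whose edges have length comparable to a \emph{scale} $\rho_n$, and maps
\[\iota_0,\iota_1:\Gamma_n\to\Gamma_{n+1},\qquad\sigma:\Gamma_{n+1}\to\Gamma_n.\]
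The maps $\iota_y$ follow Nekrashevych's contracting models of the limit space; see~\cite[\S2]{MNZ}.

\subsection{The group of $z^2-1$}
Here $F$ is free on $a,b$, and all $G_n$ are the Basilica group: $a$ exchanges $0$ and $1$, with $a|_0=b$ and $a|_1=1$, and $b=\pair{a,1}$. We use two known facts~\cite{GZ,BG,BN}: the group $G/G'$ is free abelian on $a,b$; and $G'$ is non-trivial and contains $G'\times G'$.

The substitution $\sigma:a\mapsto b,\,b\mapsto a^2$ satisfies $\sigma(w)=\pair{w,\theta(w)}$, where $\theta(a)=1$ and $\theta(b)=b$. By the first fact, it induces an endomorphism of $G$.

Let $\Gamma_n$ be the Cayley graph, with edges from $g$ to $ga$ and $gb$ of lengths $\|a\|_n$ and $\|b\|_n$. The two lengths in $\Gamma_0$ are arbitrary positive numbers, and
\[\|a\|_{n+1}=\|b\|_n,\qquad\|b\|_{n+1}=2\|a\|_n,\qquad\rho_n=2^{n/2}.\]
Given $y\in T_1$ and $g\in G$, put $z=g^{-1}(y)$ and $h=g|_z$. The map $\iota_y$ sends $g$ to $h$ if $z=0$, and to the midpoint of the edge from $h$ to $hb$ if $z=1$. It maps every $a$-edge onto half of a $b$-edge. It maps the $b$-edge leaving $g$ onto an $a$-edge if $z=0$, and collapses it if $z=1$. Orientations are preserved. The map $\sigma$ is given by the substitution.

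\subsection{Grigorchuk's groups}\label{ss:grig}
Let $A=\{1,a\}$, $B=(\Z/2)^2$ and $F=A*B$. Let $\omega=(\omega_1,\omega_2,\dots)$ be a sequence of epimorphisms $B\to A$; there are three of these. \emph{We always assume $\omega_n\neq\omega_{n+1}$ for all $n$.} Write $k_n$ for the non-trivial element of $\ker\omega_n$.

In $G_n$ the letter $a$ exchanges $0$ and $1$ with trivial restrictions, and $s\in B$ acts as $\pair{s,\omega_{n+1}(s)}$, the restrictions being read in $G_{n+1}$. The group $G_\omega=G_0$ has intermediate growth~\cite{Gr}, so it is infinite and amenable. The first Grigorchuk group arises when $\omega$ runs periodically through the three epimorphisms.

Distinct elements of $A\cup B$ act differently on $T_3$. From $(as)^2=\pair{\omega_{n+1}(s)s,\,s\omega_{n+1}(s)}$ we see that
\begin{equation}\label{eq:k}
  k_{n+1}\text{ is the only }s\in B\setminus\{1\}\text{ with }(as)^4\in R_n.
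\end{equation}
To lighten notation take $n=0$, and put $t=k_2$, so that $\omega_1(t)=a$. Lysenok's substitution $\sigma:a\mapsto ata,\,s\mapsto s$ (see~\cite{Ly}) satisfies $\sigma(w)=\pair{w,\theta(w)}$, where $\theta(a)=t$ and $\theta(s)=\omega_1(s)$.

\begin{lem}
  We have $\theta(R_1)\subset R_1$, so $\sigma$ induces a homomorphism $G_1\to G_0$.
\end{lem}
\begin{proof}
  Call the image of a word under $F\to B$ its \emph{content}. The content of a non-empty relation of $G_n$ is the product of the contents of its two restrictions, which are shorter relations of $G_{n+1}$. By induction, all relations have trivial content.

  Write $r\in R_1$ as a product of elements $s$ and $asa$. The products in $B$ of the letters of each kind are the contents of $r|_0$ and $r|_1$, so both are trivial. Since $a$ and $tat$ commute in $G_1$ by~\eqref{eq:k}, we get $\theta(r)\in R_1$.
\end{proof}

The group $\langle a,t\rangle\le G_1$ is dihedral of order $8$, so $K=\theta^{-1}(R_1)$ has index $8$ in $F$. As $G_0$ contains the image of $K\times K$, it is commensurable with $G_1\times G_1$, and hence with $G_n^{2^n}$.

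The graph $\Gamma_n$ has one edge for each $g\in G_n$, of length $\rho_n=2^n$, joining the $2$-valent vertex $gA$ to the $4$-valent vertex $gB$. With $z=g^{-1}(y)$ and $h=g|_z$ as before, $\iota_y$ maps the edge $g$ isometrically onto half of the edge $h$. It sends $gA$ to the midpoint of $h$, and $gB$ to $hB$ if $z=0$ and to $hA$ if $z=1$. It is locally injective except in this last case, where it identifies the four edges at $gB$ in pairs. The map $\sigma$ sends the edge $h$ onto the two edges $\sigma(h)$ and $\sigma(h)a$, and $hB$ to $\sigma(h)B$.

\subsection{Sections and relations}
We now treat both cases together. Put $\Gamma=\Gamma_0$, and for $v=y_1\dots y_n$ put $\iota_v=\iota_{y_n}\circ\dots\circ\iota_{y_1}:\Gamma\to\Gamma_n$. The same notation serves for maps $\Gamma_m\to\Gamma_{m+n}$. The map $\iota_v$ is $1$-Lipschitz, and
\[\iota_{g(v)}(gx)=g|_v\,\iota_v(x).\]
On fundamental groups, $\iota_y$ induces $r\mapsto r|_y$. The map $\sigma$ preserves lengths, and $\iota_0\sigma$ is the identity.

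A \emph{section} of $\iota_v$ is a map $x\mapsto g\sigma^n(x)$, where $g(0^n)=v$ and $g|_{0^n}=1$. It is a length-preserving right inverse of $\iota_v$.

\begin{lem}\label{lem:basic}
  Let $v\in T_n$.
  \begin{enumerate}
  \item Sections of $\iota_v$ exist, and $N_v$ permutes them transitively. Their images are the subgraphs $g\sigma^n(\Gamma_n)$ with $g(0^n)=v$.
  \item Every point of $\Gamma$ is within $O(\rho_n)$ of the image of a section. For $G_\omega$, every point lies in such an image.
  \item At every point of $\Gamma_n$ there are two non-commuting loops of length $O(\rho_n)$. Any two edges at a $4$-valent vertex are consecutive on a cyclically reduced loop of length $O(\rho_n)$.
  \end{enumerate}
\end{lem}
\begin{proof}
  For $n=1$ take $g=1$ or $a^{-1}$; composites of sections are sections. The admissible $g$ form one coset of $N_v$. Any $g$ with $g(0^n)=v$ becomes admissible after multiplication on the right by $\sigma^n(g|_{0^n})^{-1}$. This proves (1).

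  Given $y\in T_1$, one of $g$ and $ga$ maps $0$ to $y$. This gives (2) for $n=1$. The general case follows by induction, moving inside the image of a section and summing a geometric series.

  For (3), use the relation $[b^2,a^{-3}ba^3]$, respectively the relations $((ak_{n+1})^3as)^2$ with $s\in B\setminus\{1\}$, and their conjugates by generators.
\end{proof}

The next result is related to the observation of Grigorchuk and de la Harpe~\cite{GH} that the first Grigorchuk group is a limit of groups which are virtually products of free groups.

\begin{prop}\label{prop:split}
  There is a constant $\ell_0$ with the following property. A homomorphism $\varphi$ from $R_n$ onto a non-abelian free group factors through at most one of the maps $r\mapsto r|_0$ and $r\mapsto r|_1$. If $\varphi$ kills all $F$-conjugates of the relations of length at most $\ell_0$, then it factors through exactly one.
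\end{prop}
\begin{proof}
  Take $n=0$, and put $\sigma_0=\sigma$ and $\sigma_1(w)=a^{-1}\sigma(w)a$, so that $\sigma_y(w)|_y=w$. If $\varphi$ factors through $r|_0$, its image is $\varphi(\sigma_0R_1)$. If it also factors through $r|_1$, this image is a quotient of the cyclic group $\theta(R_1)$, which is impossible.

  We claim that, modulo finitely many relations of $G$, the groups $\sigma_0R_1$ and $\sigma_1R_1$ commute, and
  \begin{equation}\label{eq:split}
    r=\sigma_0(r|_0)\,\sigma_1(r|_1)\qquad\text{for all }r\in R_0.
  \end{equation}
  This suffices. Indeed two non-trivial commuting subgroups of a free group generate a cyclic group, so $\varphi$ must kill one of the $\sigma_yR_1$.

  For $G_\omega$, let $H\le F$ consist of the words that fix $T_1$ and have both restrictions in $K$. The groups $H\ge R_0$ and $K\ge R_1$ have finite index in $F$, so are finitely generated. Impose that $\sigma_0(k)$ and $\sigma_1(k')$ commute for all generators $k,k'$ of $K$. The right-hand side of~\eqref{eq:split} then defines a homomorphism on $H$, and it is enough to impose~\eqref{eq:split} on generators of $H$. These relations hold in $G$ and depend only on $\omega_1,\omega_2$, so $\ell_0$ is independent of $n$.

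  For the Basilica group, the required identities hold after taking restrictions in $F$. It is therefore enough to derive from finitely many relations every word $w$ that fixes $T_1$ and has freely trivial restrictions. Such a $w$ has exponent sum $0$ in $a$, so is a word in the $b_i=a^{-i}ba^i$. We have
  \[b_{2i}=\pair{b^{-i}ab^i,1},\qquad b_{2i+1}=\pair{1,b^{-i}ab^i},\]
  and the $b^{-i}ab^i$ generate freely a subgroup of $F$. So $w$ follows from the relations $[b_i,b_j]$ with $i-j$ odd. In $G$ the commutator $[a,b]=b_1^{-1}b_0$ commutes with $b$, so $b^{-i}ab^i=a[a,b]^i$, and therefore $b_4=b_2b_0^{-1}b_2$. Modulo this relation every $b_i$ lies in $\langle b_0,b_2\rangle$ or $\langle b_1,b_3\rangle$, according to the parity of $i$, and four commutators suffice.
\end{proof}

\section{Quasi-isometries and the Tree}
From now on $f:\Gamma\to\Gamma^*$ is a quasi-isometry, where $\Gamma^*$ comes from a group $G^*$ of the same kind: either both are the Basilica group, or $G=G_\omega$ and $G^*=G_{\omega^*}$. After a bounded change, $f$ and a quasi-inverse $\bar f$ send vertices to vertices and edges to edge paths. We choose $L$ so that both are $L$-Lipschitz, and both composites are within $L$ of the identity. Everything we prove for $f$ also holds for $\bar f$.

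For a path $p$, let $|p|$ be its length, and let $|p|_v$ be the length of the reduced form of $\iota_vp$. This quantity is subadditive in $p$, and does not increase when $v$ is extended. If $v$ is deep, then $\iota_v\bar ff$ and $\iota_v$ are homotopic along paths of length at most $L$, so
\begin{equation}\label{eq:inv}
  \big|\,|\bar ffp|_v-|p|_v\big|\le2L.
\end{equation}

\subsection{The boundary map}
We study $f$ through its effect on loops, an approach used for lamplighter groups by Genevois and Tessera~\cite{GT}. Write $v\leadsto u$ if the homomorphism $(\iota_uf)_*$ of fundamental groups factors through $(\iota_v)_*$.

\begin{prop}\label{prop:pi}
  There are constants $c,D$ and a homeomorphism $\pi$ of $\partial T$ such that, for all $\xi$ and $n$, the vertices $v=\xi_n$ and $u=(\pi\xi)_{n+c}$ satisfy:
  \begin{enumerate}
  \item $v\leadsto u$;
  \item every path $p$ with $|p|_v=0$ has $|fp|_u\le D\rho_n$.
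  \end{enumerate}
  The same holds for $\bar f$ and $\pi^{-1}$, and $\pi$ changes $|\xi\wedge\xi'|$ by at most $c$.
\end{prop}
\begin{proof}
  Let $u$ be deep. Then $(\iota_uf)_*$ is onto, because $\iota_uf\bar f$ is homotopic to $\iota_u$. Suppose $v\leadsto u$, and let $\kappa$ be a section of $\iota_v$. The induced homomorphism on $R_{|v|}$ is $(\iota_uf\kappa)_*$. This map is induced by an $L$-Lipschitz map, so it kills the relations of length at most $\ell_0$, at all base points, as soon as $|u|-|v|\ge c$ for a suitable constant $c\ge1$. By Proposition~\ref{prop:split}, the vertices $v$ with $v\leadsto u$ therefore form a path from the root, of length at least $|u|-c$. We increase $c$ so that all vertices of length at least $c$ are deep.

  As $u$ runs through the prefixes of a ray $\eta$, these paths increase to a ray $\pi'(\eta)$. The map $\pi'$ decreases $|\eta\wedge\eta'|$ by at most $c$. Let $\pi$ be the map obtained in the same way from $\bar f$. If $v\leadsto u$ for $f$ and $u\leadsto w$ for $\bar f$, with $w$ deep, then $(\iota_w)_*$ factors through $(\iota_v)_*$. By Proposition~\ref{prop:split} one of $v,w$ is then a prefix of the other. Hence $\pi'\pi$ is the identity, and by symmetry so is $\pi\pi'$. This proves everything except (2).

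  Let $p$ go from $x$ to $y$, with $|p|_v=0$. By Lemma~\ref{lem:basic} there are two loops at $f(x)$, of length $O(\rho_n)$, whose $\iota_u$-images do not commute. Applying $\bar f$ and moving the base point, we get loops $q_1,q_2$ at $x$, of length $O(\rho_n)$, whose images under $\iota_uf$ do not commute. A section of $\iota_v$ passing near $y$ provides loops $q_i'$ at $y$, of length $O(\rho_n)$, with $\iota_vq_i'$ homotopic to $\iota_vq_i$. By (1), the loops $q_i$ and $pq_i'p^{-1}$ have homotopic images under $\iota_uf$.

  In the tree covering $\Gamma^*_{n+c}$ we thus have two non-commuting deck transformations that move both ends of a lift of $\iota_ufp$ by at most $N=O(\rho_n)$. These ends lie within $N/2$ of both axes. The axes overlap in a length at most $2N$, since otherwise a commutator would fix a point. Therefore $|fp|_u\le3N$.
\end{proof}

Since $(\iota_v)_*$ is onto, any two points with the same $\iota_v$-image are joined by a path with $|p|_v=0$. Their images under $\iota_uf$ are therefore within $D\rho_n$ of each other.

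\subsection{Stretch factors}
In analogy with the stretch factors of maps between finite graphs~\cite{FrM}, define
\[\Lambda(u)=\lim_{\ell\to\infty}\frac1\ell\sup_{|p|\le\ell}|fp|_u.\]
By subadditivity the limit exists and is an infimum. Define $\bar\Lambda(v)$ in the same way from $\bar f$, and put
\[\lambda(\xi)=\lim_{n\to\infty}\Lambda((\pi\xi)_n),\qquad\bar\lambda(\xi)=\lim_{n\to\infty}\bar\Lambda(\xi_n).\]
These are non-increasing limits of locally constant functions. So $\lambda$ and $\bar\lambda$ are upper semicontinuous and at most $L$. On a cylinder where $\lambda$ is constant the convergence is uniform. On such a cylinder, for each $\varepsilon>0$ there is thus a constant $C$ with
\begin{equation}\label{eq:upper}
  |fp|_{(\pi\xi)_n}\le(\lambda+\varepsilon)|p|+C
\end{equation}
for all paths $p$, all $\xi$ in the cylinder and all large $n$.

\begin{lem}\label{lem:loop}
  Let $u=(\pi\xi)_m$ and $w=\xi_n$, with $n\ge m+c$. Let $p$ be the image of a cyclically reduced loop under a section of $\iota_w$. Then $|p|\le\bar\Lambda(w)|fp|_u$. Moreover $\lambda\bar\lambda\ge1$ everywhere.
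\end{lem}
\begin{proof}
  Let $q_k$ be the image, under a section of $\iota_u$, of the reduced form of $\iota_uf(p^k)$. It is homotopic to a concatenation $r\,f(p^k)\,r'$ with $|r|_u=|r'|_u=0$. By~\eqref{eq:inv} and Proposition~\ref{prop:pi}(2) for $\bar f$, we have
  \[k|p|=|p^k|_w\le|\bar fq_k|_w+O(1)\qquad(k\to\infty).\]
  Since $|q_k|=|f(p^k)|_u$, this gives $|p|\le\bar\Lambda(w)\lim_k|f(p^k)|_u/k$. The limit is at most $|fp|_u$, and also at most $\Lambda(u)|p|$.
\end{proof}

\begin{prop}\label{prop:branch}
  Suppose that on a cylinder $v_0$ the function $\lambda$ is constant and $\lambda\bar\lambda=1$, and that $\pi$ maps every cylinder in $v_0$ onto a cylinder. Let $v\subset v_0$ have length $n$, and let $\kappa$ be a section of $\iota_v$. Then, uniformly as $n\to\infty$,
  \begin{enumerate}
  \item $|f\kappa e|_{\pi v}=\lambda|e|+o(\rho_n)$ for every edge $e$ of $\Gamma_n$;
  \item $\iota_{\pi v}f\kappa$ sends every $4$-valent vertex within $o(\rho_n)$ of a $4$-valent vertex.
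  \end{enumerate}
\end{prop}
\begin{proof}
  By~\eqref{eq:upper}, paths of length $O(\rho_n)$ satisfy $|fp|_{\pi v}\le\lambda|p|+o(\rho_n)$.

  Let $x$ be a $4$-valent vertex of $\Gamma_n$; it is the translate by some $g\in G_n$ of the vertex $1$, respectively $B$. Its four edges $e_1,\dots,e_4$ lie in $g\sigma^{2c}(\Gamma_{n+2c})$, which is the image of a section of $\iota_y$ for $y=g(0^{2c})$. By Lemma~\ref{lem:basic}(3), for $i\neq j$ the path $q=\kappa(e_i^{-1}e_j)$ is the beginning of a loop $p$ of length $O(\rho_n)$ to which Lemma~\ref{lem:loop} applies, with $w=vy$ and $u=\pi v$. So $|fp|_{\pi v}\ge\lambda|p|-o(\rho_n)$. Subtracting the upper bound for the rest of $p$, we get
  \[|fq|_{\pi v}\ge\lambda(|e_i|+|e_j|)-o(\rho_n).\]
  Together with the upper bound for $e_j$, this gives (1) for $e_i$.

  Now lift the images of the $e_i$ to the covering tree, from a common origin. Their reduced forms have length $\lambda|e_i|+o(\rho_n)$, and pairwise overlap $o(\rho_n)$. The median of three of their endpoints is therefore a branch point within $o(\rho_n)$ of the origin.
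\end{proof}

We end this section with a criterion. In it, group elements are identified with vertices or edges of the graphs.

\begin{lem}\label{lem:crit}
  Suppose that for every deep $v$ the set $\pi v$ is a cylinder, and that there are an isomorphism $\tau_v:G_{|v|}\to G^*_{|\pi v|}$ and an element $h_v$ such that $\iota_{\pi v}f(g)$ is at bounded distance from $h_v\tau_v(g|_v)$ for all $g$ fixing $v$. Then $f$ is at bounded distance from a commensuration.
\end{lem}
\begin{proof}
  Composing $\tau_v$ with conjugation by $h_v$, we may assume $h_v=1$. Fix a large $n$, and let $S^*\le G^*$ be the finite-index subgroup fixing all $\pi v$ with $v\in T_n$. After a bounded change, $f$ maps $S_n$ into $S^*$. The injective homomorphisms
  \[E(g)=(\tau_v(g|_v))_{v\in T_n}\text{ on }S_n,\qquad E^*(g)=(g|_{\pi v})_{v\in T_n}\text{ on }S^*\]
  have the same target, and $E^*f$ is at bounded distance from $E$. The images of $E$ and $E^*$ are thus subgroups at finite Hausdorff distance, so their intersection has finite index in both. Then $(E^*)^{-1}E$ is the required commensuration.
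\end{proof}

\section{The Group of $z^2-1$}
In this section $G=G^*$ is the Basilica group. We control the stretch factors by means of its many virtually abelian quotients.

\begin{lem}\label{lem:coset}
  Let $U\subset\partial T$ be clopen, and fix $m$. Then $f(N_Ux)$ lies within bounded distance of $(N_{\pi U}\cap S_m)f(x)$, uniformly in $x\in G$.
\end{lem}
\begin{proof}
  Let $U$ be a union of cylinders of length $n$. Then $\pi U$ is a union of cylinders $u$ of length $n+c$. Put $x'=f(x)$ and $y'=f(kx)$ with $k\in N_U$. By Proposition~\ref{prop:pi}, the points $\iota_ux'$ and $\iota_uy'$ are at bounded distance for each of these $u$. This leaves finitely many possibilities for the action of $y'^{-1}x'$ on $x'^{-1}(\pi U)$ and on $T_m$. Choose once and for all an element $h\in G$ realizing each possibility. Then $y'hx'^{-1}\in N_{\pi U}\cap S_m$.
\end{proof}

Define the \emph{heights} $\alpha_v,\beta_v:\Gamma\to\R$ by composing $\iota_v$ with the exponent sums of $a$ and $b$, extended affinely to edges. We normalize them to vanish at $1$. They are Lipschitz and $N_v$-invariant, and the description of $\iota_y$ gives
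\begin{equation}\label{eq:heights}
  \beta_{v0}=\beta_{v1}=\alpha_v/2,\qquad\alpha_{v0}+\alpha_{v1}=\beta_v.
\end{equation}
If $|v|\le m$, they restrict to homomorphisms on $S_m$.

For a union $U$ of cylinders of length $m$, let $\LL(U)$ be the span of the heights $\alpha_v,\beta_v$ with $v\in T_m$ and $v\subset U$. Their common kernel in $S_m$ is $(N_U\cap S_m)(G')^{2^m}$. If $U$ and $V$ are disjoint, then
\[M(U,V)=(N_U\cap S_m)(N_V\cap S_m)\]
is a normal subgroup of $S_m$ containing $(G')^{2^m}$. The quotient is finitely generated abelian, of rank $\dim(\LL(U)\cap\LL(V))$.

\begin{prop}\label{prop:cyl}
  The map $\pi$ sends every deep cylinder onto a cylinder.
\end{prop}
\begin{proof}
  Put $r(U)=\dim(\LL(U)\cap\LL(U^c))$, with $m$ large and even. By Lemma~\ref{lem:coset}, $f$ and $\bar f$ induce quasi-isometries between the quotients of the Cayley graph by $M(U,U^c)$ and by $M(\pi U,\pi U^c)$. Hence $r(\pi U)=r(U)$. Call a non-empty set \emph{small} if it lies in a cylinder of length $4$. It suffices to show that a small set $U$ has $r(U)=2$ if and only if it is a cylinder.

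  Build two graphs $\Delta,\Delta'$ with edge set $T_m$ as follows. Start from a single edge, and $m$ times over replace each edge $v$ by two edges $v0,v1$, alternately in parallel and in series. The graph $\Delta$ begins with a parallel step, and $\Delta'$ with a series step. Label an edge $v$ by $\alpha_v$ if the next step would be parallel, and by $\beta_v$ otherwise. Up to powers of $2$ depending on the level, \eqref{eq:heights} says that each $g\in S_m$ defines potentials on $\Delta$ and $\Delta'$ having these labels as differences.

  These potentials span all pairs of potentials, modulo constants. Indeed, powers of $a$ and $b$ prescribe the two initial differences. Moreover, consider the element that acts below $v$ as $ba^{-1}b^{-1}a=\pair{a,a^{-1}}$, and trivially elsewhere. A power of it changes the potential at the vertex between $v0$ and $v1$, and at no other vertex created by that time.

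  Thus $r(U)$ is a sum of contributions from $\Delta$ and $\Delta'$. By a dimension count, each is the first Betti number of an incidence graph: its vertices are the components of the subgraphs $U$ and $U^c$, and it has an edge for each vertex they share. A small cylinder and its complement are connected and share two vertices, so small cylinders have $r=2$.

  We next show that a small set $W$ sharing only two vertices $p,q$ of $\Delta$ with its complement is a cylinder. Let $D_j$ be the stage of $\Delta$ with edge set $T_{2j}$, and take the first $D_j$ containing $p$ and $q$. The set $W$ is a union of classes of edges that are connected without passing through $p$ or $q$. If $j\le1$, every class contains a cylinder of length $3$, so $W$ is not small. So $j\ge2$, and we may assume $q\notin D_{j-1}$. Then $D_j\setminus\{q\}$ is $2$-connected, being obtained from $D_{j-1}$ by replacing each edge with one or two paths. All edges of $\Delta$ therefore form one class, apart from those in a possible edge $v$ of $D_j$ joining $p$ to $q$. The latter form the classes $v0$ and $v1$, or the single class $v$ if $|v|=m$. So $W$ is a cylinder.

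  Finally, let $U$ be small with $r(U)=2$. In both graphs some cycle has edges in $U$ and in $U^c$, so each graph contributes exactly $1$. As $\Delta$ is $2$-connected, its incidence graph has no leaves, so it is a cycle. The components of $U$ and $U^c$ thus form a necklace of an even number of beads, one of which contains the complement of a cylinder of length $4$. Any run of consecutive beads avoiding that one is a cylinder, by the previous paragraph. With four or more beads we would get two cylinders that overlap without being nested. So there are two beads, and $U$ is a cylinder.
\end{proof}

It follows that, for deep $v$, the map $\pi$ sends the children of $v$ to the children of $\pi v$.

\begin{prop}\label{prop:linear}
  For every deep $v$ there is a number $\mu_v\neq0$ such that $\alpha_{\pi v}\circ f-\mu_v\alpha_v$ is bounded. Moreover $\mu_{vyz}=\mu_v$ for all $y,z\in T_1$.
\end{prop}
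\begin{proof}
  Write $\approx$ for equality up to a bounded error, put $\varphi_w=\alpha_{\pi w}\circ f$, and take $m$ large. For both $y\in T_1$ we have $\varphi_v=2\beta_{\pi(vy)}\circ f$. By Lemma~\ref{lem:coset}, $\varphi_v(kx)\approx\varphi_v(x)$ for all $k\in M(v0,v1)$. The graphs $\Delta,\Delta'$ show that $\LL(v0)\cap\LL(v1)=\R\alpha_v$. Hence $\varphi_v\approx\psi\circ\alpha_v$ on $S_m$, for some function $\psi$.

  Next, $\varphi_v=2\varphi_{v00}+2\varphi_{v01}$. Take $k\in N_{v00}\cap S_m$ and $l\in N_{v01}\cap S_m$. Lemma~\ref{lem:coset} gives $\varphi_{v00}(kl)\approx\varphi_{v00}(l)$ and $\varphi_{v00}(k)\approx0$. Since $kl=(klk^{-1})k$, it also gives $\varphi_{v01}(kl)\approx\varphi_{v01}(k)$ and $\varphi_{v01}(l)\approx0$. Therefore
  \[\varphi_v(kl)\approx\varphi_v(k)+\varphi_v(l).\]
  The height $\alpha_v$ lies neither in $\LL(v00)$ nor in $\LL(v01)$, so $\alpha_v(k)$ and $\alpha_v(l)$ both range over non-zero subgroups of $\Z$. On their intersection $\psi$ is a quasimorphism, so is linear up to a bounded error. Thus $\varphi_v\approx\mu_v\alpha_v$ on a finite-index subgroup, and hence on $\Gamma$.

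  We have $\mu_v\neq0$ because $\varphi_v$ is unbounded. The last claim follows from $\alpha_v=2\alpha_{vy0}+2\alpha_{vy1}$ and the linear independence of these two heights.
\end{proof}

\begin{prop}\label{prop:basilica}
  Every quasi-isometry of the Basilica group is at bounded distance from a commensuration.
\end{prop}
\begin{proof}
  Fix a deep vertex $v_0$, and consider only vertices $v$ below it. Then $\mu_v$ depends only on the parity of $|v|$. We may therefore choose the two edge lengths of $\Gamma^*$ so that
  \[|\mu_v|\,\|a\|^*_{|\pi v|}=\|a\|_{|v|}\qquad\text{for all such }v.\]
  This changes the constants $L,c,D$, but not $\pi$.

  For a path $p$, let $h_v(p)\in\R^2$ be the increment of $(\|a\|_{|v|}\alpha_v,\|b\|_{|v|}\beta_v)$ along $p$, and give $\R^2$ the $\ell^1$-norm. Then $\|h_v(p)\|\le|p|_v$. By Proposition~\ref{prop:linear} and~\eqref{eq:heights},
  \begin{equation}\label{eq:hf}
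    h_{\pi v}(fp)=h_v(p)+O_v(1),
  \end{equation}
  up to fixed signs of the two coordinates. Suppose $u$ lies an even number of levels below $u_1$. The map between the corresponding graphs either collapses an edge, or maps it isometrically into an edge with the same label and orientation. Applying this to the reduced form of $\iota_{u_1}q$ gives
  \begin{equation}\label{eq:hq}
    \|h_u(q)-h_{u_1}(q)\|\le|q|_{u_1}-|q|_u.
  \end{equation}

  We first show $\lambda=\bar\lambda=1$ on $v_0$. Fix $\xi\in v_0$ and $\varepsilon>0$, and choose a prefix $u_1$ of $\pi\xi$ with $\Lambda(u_1)<\lambda+\varepsilon$. Given a large $\ell$, choose a prefix $u$ of $\pi\xi$, of the same parity as $u_1$, at whose level the edges are longer than $L\ell$. As $\Lambda(u)\ge\lambda$, some path $p$ with $|p|\le\ell$ has $|fp|_u\ge(\lambda-\varepsilon)\ell$. The reduced form of $\iota_ufp$ passes through at most one vertex, so $\|h_u(fp)\|=|fp|_u$. By~\eqref{eq:hf} and~\eqref{eq:hq},
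  \[\ell+O(1)\ge\|h_{u_1}(fp)\|\ge2|fp|_u-|fp|_{u_1}\ge(\lambda-3\varepsilon)\ell-O(1),\]
  with constants independent of $\ell$. Hence $\lambda\le1$. Symmetrically $\bar\lambda\le1$, and Lemma~\ref{lem:loop} gives equality.

  Now let $v$ have large length $n$. Let $\kappa$ be a section of $\iota_v$, let $e$ be an edge of $\Gamma_n$, and put $p=\kappa e$. Given $\varepsilon>0$, let $v_1$ be a prefix of $v$ of bounded length, of the same parity as $v$, with $\Lambda(\pi v_1)<1+\varepsilon$. By Proposition~\ref{prop:branch}(1) and~\eqref{eq:hq},
  \[\|h_{\pi v}(fp)-h_{\pi v_1}(fp)\|\le\varepsilon|e|+o(\rho_n),\qquad h_{v_1}(p)=h_v(p).\]
  Using~\eqref{eq:hf} at $v_1$, we find $h_{\pi v}(fp)=\pm h_v(p)+o(\rho_n)$.

  The map $\varphi=\iota_{\pi v}f\kappa$ thus sends an $a$-edge to a path with exponent sum $\mu_v+o(1)$ in $a$. By Proposition~\ref{prop:branch}(2) the ends of this path are close to vertices, so $\mu_v\in\Z$. Symmetrically $1/\mu_v\in\Z$, so $\mu_v=\pm1$, for both parities. Corresponding edges therefore have equal lengths, and by Proposition~\ref{prop:branch}(1) the image of an $a$-edge reduces, up to $o(\rho_n)$, to a single $a$-edge. The same holds for $b$.

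  For large $n$, the map $\varphi$ is therefore within $o(\rho_n)$ of a map $g\mapsto g_0\tau(g)$, where $\tau(a)=a^{\pm1}$ and $\tau(b)=b^{\pm1}$. In particular $\tau$ is well defined on $G$; it is an automorphism because $\tau^2=1$.

  Finally, if $g$ fixes $v$, then $g\kappa(1)\in N_v\kappa(g|_v)$. By Lemma~\ref{lem:coset}, $\iota_{\pi v}f(g)$ is at bounded distance from $\varphi(g|_v)$. Finitely many cylinders $v_0$ cover $\partial T$, so Lemma~\ref{lem:crit} applies.
\end{proof}

\section{Grigorchuk's Groups}
In this section $G=G_\omega$ and $G^*=G_{\omega^*}$. There are now no heights. Instead we use that the sections of $\iota_w$ cover $\Gamma$, so that $N_w$ is transitive on every fibre of $\iota_w$. The following averaging argument is in the spirit of the coarse differentiation of Eskin, Fisher and Whyte~\cite{EFW}.

\begin{lem}\label{lem:ball}
  For every $\delta>0$ there are $\varepsilon>0$ and $j\ge1$ with the following property. Let $\xi\in\partial T$ and $n\ge j$, and put $\lambda=\lambda(\xi)$, $w=\xi_n$, $u=(\pi\xi)_{n+c}$. Assume that
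  \[|fp|_u\le(\lambda+\varepsilon)|p|+\varepsilon2^n\qquad\text{for all paths }p.\]
  Then $\Gamma$ contains a ball of radius $2^{n-1}$ in which every path satisfies
  \[|fp|_u\ge\lambda|p|_w-\delta2^n.\]
\end{lem}
\begin{proof}
  Let $\widetilde\Gamma_n$ be the universal cover of $\Gamma_n$, and let $I:\widehat\Gamma\to\widetilde\Gamma_n$ be the pull-back of $\iota_w$. Then $\widehat\Gamma$ is the connected cover of $\Gamma$ with group $\ker(\iota_w)_*$, and $N_w$ acts on it, transitively on each fibre of $I$. Since $w\leadsto u$, the map $\iota_uf$ lifts to a map $J$ from $\widehat\Gamma$ to the tree covering $\Gamma^*_{n+c}$.

  For a point $o$ of that tree, put $h(x)=d(o,J(x))$. By Proposition~\ref{prop:pi}, $h$ varies by at most $D2^n$ on each fibre of $I$. The group $N_w$ is amenable. Averaging $h(kx)$ over $k\in N_w$ with a right-invariant mean gives a function $\bar h$ on $\widetilde\Gamma_n$. It is $L$-Lipschitz, since paths lift through sections.

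  Take $\varepsilon<1/L$, so that $\varepsilon<\lambda$. For some $o$ there is an edge $e$ along which $\bar h$ increases by at least $(\lambda-\varepsilon)2^n$. Otherwise, taking for $o$ the image of the origin of a lift of $p$, we would get $|fp|_u\le(\lambda-\varepsilon)|p|+O(1)$ for all $p$, whereas $\Lambda(u)\ge\lambda$.

  Identify $I^{-1}(e)$ with its image in $\Gamma$. Let $t\in[0,2^n]$ be the coordinate along $e$, and put $\psi=h-(\lambda+\varepsilon)t$, with average $\bar\psi$. Call a segment \emph{vertical} if $I$ maps it isometrically into $e$. By hypothesis, $\psi$ increases by at most $\varepsilon2^n$ along an upward vertical segment. Hence $\bar\psi(t')-\bar\psi(t)\le\varepsilon2^n$ for $t<t'$. Since $\bar\psi(2^n)-\bar\psi(0)\ge-2\varepsilon2^n$, we also have $\bar\psi(t')-\bar\psi(t)\ge-4\varepsilon2^n$. So for every vertical segment, with ends $x$ and $y$,
  \begin{equation}\label{eq:mean}
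    \operatorname{mean}_{k\in N_w}|\psi(ky)-\psi(kx)|\le6\varepsilon2^n.
  \end{equation}

  Let $v=\xi_{n-j}$. Choose a point $x$ over the midpoint of $e$, and a section of $\iota_v$ whose image $Z$ contains $x$. Let $Y$ be the ball of radius $2^{n-1}$ about $x$ in $Z\cong\Gamma_{n-j}$. It consists of at most $4^{2^j}$ edges of $\Gamma_{n-j}$, all vertical. By~\eqref{eq:mean} there is $k\in N_w$ such that $\psi$ varies by at most $7\cdot4^{2^j}\varepsilon2^n$ on the ends of the corresponding segments of $kY$. The set $kZ$ is again the image of a section of $\iota_v$.

  Let $y$ be joined to $kx$ by a path $q$ of length at most $2^{n-1}$. Let $q'$ be the path in $kY$ from $kx$ with $\iota_vq'=\iota_vq$, and let $y'$ be its end. The path $q^{-1}q'$ stays over $e$ and has $|q^{-1}q'|_v=0$. So $|\psi(y)-\psi(y')|\le D2^{n-j}$ by Proposition~\ref{prop:pi}. As $\psi$ is $(2L+1)$-Lipschitz along paths, it varies on the ball of radius $2^{n-1}$ about $kx$ by at most
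  \[\big(7\cdot4^{2^j}\varepsilon+2(D+2L+1)2^{-j}\big)2^n.\]
  Choose first $j$ and then $\varepsilon$ to make this at most $\delta2^n$. For a path $p$ in this ball, $|p|_w$ is the difference of the values of $t$ at its ends, and $|fp|_u$ is at least the difference of the values of $h$. The claim follows.
\end{proof}

We compare this with a length that can be read off the tree. A \emph{bouquet} is a pair of loops with a common base point. Its \emph{$w$-width} is the supremum of $|q|_w$ over all paths $q$ that run along these loops.

\begin{lem}\label{lem:width}
  Let $w$ be a vertex of length at least $i+4$, and let $v$ be its prefix of length $i$.
  \begin{enumerate}
  \item A bouquet whose loops have non-commuting $\iota_v$-images has $w$-width at least $4\cdot2^i$.
  \item Let $w'\in T_{i+m}$, with $m\ge1$ and $|w\wedge w'|=i$. Every ball of radius $C_m2^i$ contains a bouquet of $w$-width at most $4\cdot2^i$ whose loops have non-commuting $\iota_{w'}$-images. The constant $C_m$ depends only on $m$.
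  \end{enumerate}
\end{lem}
\begin{proof}
  (1) In the tree covering $\Gamma_i$, the lifts of paths along the bouquet cover the minimal invariant subtree of a non-abelian free group. This subtree has no leaves and is not a line. So it contains three segments of two edges issuing from one $4$-valent vertex. The projection to level $|w|$ is isometric on each of these segments, and identifies the edges at that vertex at most in pairs. Two of the segments therefore form a path of length $4\cdot2^i$ whose image is reduced.

  (2) Using a section of $\iota_v$ through the centre of the ball, we may assume $i=0$. Choose $j\in\{3,4\}$ with $\omega_j\neq\omega_1$. Since $G$ is transitive on $T_4$, within bounded distance of the centre there is an edge $x$ such that $z=x^{-1}(w)$ begins with $110^{j-3}1$. Consider the words
  \[e_1=k_1,\qquad e_2=ak_2a,\qquad e_3=k_2a\,k_j\,ak_2.\]
  The letter $k_l$ acts trivially below $0^{l-1}1$. Thus $k_1$, $k_2$, $k_j$ act trivially below $z$, $a(z)$, $ak_2(z)$ respectively. So the path that starts at $x$ and reads any product of $e_1,e_2,e_3$ is mapped by $\iota_w$ into the image of the four consecutive edges $xa,x,xk_2,xk_2a$. Bouquets of such paths have $w$-width at most $4$.

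  The vertex $x^{-1}(w')$ begins with $0$. The restrictions of $e_1,e_2,e_3$ at $0$ are $k_1,a,k_2ak_2$, which generate a subgroup of index $2$ in $F$. Their restrictions at $1$ are $1,k_2,ak_ja$, which generate a dihedral group.

  By Lemma~\ref{lem:basic} there are $r,r'\in R_1$, of length bounded in terms of $m$, which read at the edge $x|_0$ two loops whose images at level $m$, in the direction $w'$, do not commute. Their squares are the restrictions at $0$ of words $e,e'\in\langle e_1,e_2,e_3\rangle$ of bounded length. Take two non-commuting words in the second derived subgroup of the free group of rank $2$, and evaluate them at $e,e'$. The results are relations of $G$: their restrictions at $0$ lie in $R_1$, and those at $1$ are trivial. Their $\iota_{w'}$-images do not commute, because two non-commuting elements of a free group generate freely.
\end{proof}

\begin{prop}\label{prop:conformal}
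  The function $\lambda$ is locally constant, and $\lambda\bar\lambda=1$. Every deep cylinder $v$ is mapped by $\pi$ onto a cylinder, and $\lambda=2^{|\pi v|-|v|}$ on $v$.
\end{prop}
\begin{proof}
  Take $\xi\neq\xi'$, and put $i=|\xi\wedge\xi'|$ and $i'=|\pi\xi\wedge\pi\xi'|$, so that $|i-i'|\le c$. Let $n=i+k$, where $k\ge4$ is a large constant depending only on $L$ and $c$. Put $w=\xi_n$ and $u=(\pi\xi)_{n+c}$. Fix $\delta>0$. If $i$ is large enough, Lemma~\ref{lem:ball} applies and provides a ball, with centre $x$.

  Apply Lemma~\ref{lem:width}(2) in $\Gamma^*$, to $u$ and $u'=(\pi\xi')_{i'+2c}$. We obtain a bouquet $P$ within $O(2^i)$ of $f(x)$, of $u$-width at most $4\cdot2^{i'}$, whose loops have non-commuting $\iota_{u'}$-images. By our choice of $k$, the bouquet $\bar fP$ lies in the ball. Since $\xi_i=\xi'_i\leadsto u'$ and $\iota_{u'}f\bar f$ is homotopic to $\iota_{u'}$, its loops have non-commuting $\iota_{\xi_i}$-images. By Lemma~\ref{lem:width}(1) its $w$-width is at least $4\cdot2^i$. Lemma~\ref{lem:ball} and~\eqref{eq:inv} now give
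  \begin{equation}\label{eq:link}
    4\cdot2^{i'}+2L\ge4\lambda(\xi)2^i-\delta2^{i+k}.
  \end{equation}
  Hence $\lambda(\xi)\le\liminf_{\xi'\to\xi}2^{i'-i}$, and symmetrically $\bar\lambda(\xi)\le\liminf_{\xi'\to\xi}2^{i-i'}$. As $\lambda\bar\lambda\ge1$, we conclude that $\lambda=1/\bar\lambda$ is a power of $2$. Both $\lambda$ and $\bar\lambda$ are upper semicontinuous, so both are locally constant.

  By~\eqref{eq:upper}, the threshold on $i$ for~\eqref{eq:link} may now be chosen independently of $\xi$. Taking $\delta$ small and comparing powers of $2$, we get $\lambda(\xi)\le2^{i'-i}$ whenever $i$ is large. The symmetric inequality gives $\lambda(\xi)=2^{i'-i}$, which is the last claim.
\end{proof}

\begin{prop}\label{prop:grig}
  Every quasi-isometry $G_\omega\to G_{\omega^*}$ is at bounded distance from a commensuration. Moreover, for every deep $v$ there is $\tau\in\Aut(B)$ with $\omega^*_{|\pi v|+j}\circ\tau=\omega_{|v|+j}$ for all $j\ge1$.
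\end{prop}
\begin{proof}
  Let $\pos_v(x)\in[0,1]$ be the distance from $\iota_v(x)$ to the nearest $4$-valent vertex, divided by $2^{|v|}$. Lift the segment realizing this distance by a section through $x$. Then~\eqref{eq:upper} and Propositions~\ref{prop:branch} and~\ref{prop:conformal} give $\pos_{\pi v}(fx)\le\pos_v(x)+o(1)$ as $|v|\to\infty$, uniformly in $x$. The same holds for $\bar f$. So for all deep $v$ and all $x$,
  \begin{equation}\label{eq:pos}
    |\pos_{\pi v}(fx)-\pos_v(x)|<1/100.
  \end{equation}

  Fix a deep $v$. Call $x$ \emph{central} if $\iota_v(x)$ is the midpoint of an edge $P(x)\in G_{|v|}$. By~\eqref{eq:pos}, $\iota_{\pi v}f(x)$ is then near the midpoint of an edge $Q(x)\in G^*_{|\pi v|}$.

  On an edge $g$, the map $\iota_y$ acts on positions by an inverse branch of the tent map: $t\mapsto t/2$ if $g^{-1}(y)=0$, and $t\mapsto1-t/2$ otherwise. So for $y\in T_3$ and central $x$, the number $\pos_{vy}(x)$ is one of $\frac1{16},\frac3{16},\dots,\frac{15}{16}$. It corresponds bijectively to $P(x)^{-1}(y)$, by a rule independent of $\omega$. Define a permutation $\vartheta$ of $T_3$ by $\pi(vy)=(\pi v)\vartheta(y)$. Applying~\eqref{eq:pos} to the vertices $vy$, we obtain
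  \begin{equation}\label{eq:PQ}
    Q(x)=\vartheta P(x)\quad\text{on }T_3.
  \end{equation}

  Consider a path between central points $x,x'$, with no central point in its interior. Along it either $\pos_v\le\frac12$ or $\pos_v\ge\frac12$. In the first case its $\iota_v$-image avoids the $2$-valent vertices, and by~\eqref{eq:pos} so does its image under $\iota_{\pi v}f$. Hence $P(x')=P(x)s$ and $Q(x')=Q(x)s^*$, with $s,s^*\in B$. In the second case the same holds with $s,s^*\in A$. By~\eqref{eq:PQ}, $s$ and $s^*$ act in the same way on $T_3$. Therefore $s^*=\tau(s)$, where $\tau$ is the automorphism of $F$ that fixes $a$ and is determined on $B$ by
  \[\omega^*_{|\pi v|+j}\circ\tau=\omega_{|v|+j}\qquad(j=1,2).\]

  So whenever $P$ reads a word along a path, $Q$ reads its image under $\tau$. Loops in the image of a section show that $\tau(R_{|v|})\subset R^*_{|\pi v|}$, and by symmetry equality holds. Thus $\tau$ induces an isomorphism $G_{|v|}\to G^*_{|\pi v|}$, and $Q=h\,\tau(P)$ for a constant $h$. If $g$ fixes $v$ and $x$ is central, then $gx$ is central and $P(gx)=g|_vP(x)$. Lemma~\ref{lem:crit} therefore applies.

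  For the last claim, note that $R_n$ determines $\omega_{n+1}$ by~\eqref{eq:k}, and then determines $R_{n+1}=\{r|_0:r\in R_n\}$. By induction it determines all $\omega_{n+j}$ with $j\ge1$.
\end{proof}

\section{Rigidity}
Let $G$ be as in Theorem~\ref{thm:main}.

\begin{prop}\label{prop:qi}
  The natural map $\Comm(G)\to\QI(G)$ is an isomorphism, and left translations embed $G$ in $\QI(G)$. For the first Grigorchuk group, $\QI(G)$ is finitely presented, infinite and simple.
\end{prop}
\begin{proof}
  The map is onto by Propositions~\ref{prop:basilica} and~\ref{prop:grig}. If a commensuration $\varphi$ is at bounded distance from the identity, then $x^{-1}\varphi(x)$ takes finitely many values. So the fixed subgroup of $\varphi$ has finite index, and the map is injective.

  Translation by $g$ is at bounded distance from the identity only if $g$ has finitely many conjugates. If $g$ moves a vertex $v$, then its conjugates by the infinitely many elements supported below $v$ are all distinct.

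  The last claim is R\"over's theorem~\cite{Ro} that the abstract commensurator of the first Grigorchuk group is a finitely presented infinite simple group.
\end{proof}

Passing from quasi-isometries to groups is a standard step, as in~\cite{Sch}. It usually needs uniform constants. Here we use instead that $\Comm(G)$, and hence $\QI(G)$, is countable.

\begin{prop}\label{prop:rigid}
  Every finitely generated group $H$ quasi-isometric to $G$ has a finite-index subgroup that maps, with finite kernel, onto a finite-index subgroup of $G$.
\end{prop}
\begin{proof}
  Let $\Omega$ be the set of quasi-isometries $\Psi:H\to G$ with $\Psi(1)=1$ and with fixed, large enough constants. It is non-empty and compact for pointwise convergence. The group $H$ acts on it by $(\Psi\cdot h)(x)=\Psi(h)^{-1}\Psi(hx)$. Choose a minimal non-empty closed invariant subset $\Omega_0$.

  Since $\QI(G)$ is countable, $\Omega_0$ is a countable union of closed sets, each consisting of the maps within a given distance of a given map. By Baire's theorem, there is a non-empty open set $U\subset\Omega_0$ all of whose elements are at bounded distance from each other. Fix $\Psi\in U$. By minimality and compactness, the set $S=\{h\in H:\Psi\cdot h\in U\}$ is coarsely dense in $H$.

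  Conjugating left translations by $\Psi$ gives a homomorphism $\chi:H\to\QI(G)$. For $h\in S$, the class $\chi(h)$ is that of the translation by $\Psi(h)$. So $H_0=\chi^{-1}(G)$ contains $S$, and has finite index in $H$. The homomorphism $\chi:H_0\to G$ is Lipschitz and agrees with $\Psi$ on $S$, so it is a quasi-isometry. It therefore has finite kernel and finite-index image.
\end{proof}

\begin{prop}\label{prop:class}
  The groups $G_\omega$ and $G_{\omega^*}$ are quasi-isometric if and only if there is $\tau\in\Aut(B)$ with $\omega^*_n\circ\tau=\omega_n$ for all large $n$.
\end{prop}
\begin{proof}
  If the condition holds, then $G_n=G_n^*$ for large $n$, and both groups are commensurable with $G_n^{2^n}$.

  Conversely, let $f$ be a quasi-isometry. Consider the integers $k$ for which some $\tau$ satisfies $\omega^*_{n+k}\circ\tau=\omega_n$ for all large $n$. By Proposition~\ref{prop:grig} this set contains $|\pi v|-|v|$ for all deep $v$. It is therefore a coset $k_0+p\Z$, with $p\ge0$. For large $n$ the cylinders $\pi v$ with $v\in T_n$ partition $\partial T$, so in $\Z[\frac12]$ we have
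  \[1=\sum_{v\in T_n}2^{-|\pi v|}\equiv2^{-k_0}\sum_{v\in T_n}2^{-|v|}=2^{-k_0}\pmod{2^p-1}.\]
  This forces $k_0\in p\Z$, so $k=0$ belongs to the set.
\end{proof}

Sequences $\omega$ with repeated terms are not covered by these proofs, and neither are the iterated monodromy groups of other polynomials.

\end{document}
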